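\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ff}{\mathfrak f}
\newcommand{\e}{\mathbf e}
\newcommand{\tK}{\widetilde K}
\newcommand{\tH}{\widetilde H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Pf}{Pf}

\title{Sharp cohomology bounds for all arithmetic quotients of a quasi-split $U(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

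\begin{abstract}
Let $\Gamma$ be any lattice of $\Q$-rank two in $SU(2,2)$, and let $V$ be its covolume. We show that its $L^2$ cohomology has dimension $O(V^{8/15})$ in degree 3, and at most $V^{2/5+O(1/\log\log V)}$ in degree 2. The constants are absolute, and both bounds are best possible up to the values of these constants. The proof combines Mok's endoscopic classification with $p$-adic Fourier restriction estimates.
\end{abstract}

\maketitle

\section{Introduction}

Write $U(4)$ for the quasi-split unitary group attached to an imaginary quadratic field $E$, and put $G=SU(4)$, so that $G(\R)=SU(2,2)$. We consider lattices $\Gamma\subset SU(2,2)$ commensurable with $G(\Z)$. As $E$ varies these are, up to automorphisms of $SU(2,2)$, all the lattices of $\Q$-rank two. Let $h^i_{(2)}(\Gamma)$ be the dimension of the space of square-integrable harmonic $i$-forms on the 8-dimensional locally symmetric space of $\Gamma$. Let $V=V(\Gamma)$ be the covolume, for a fixed Haar measure scaled so that all lattices have $V\ge16$. The degrees in which the growth of $h^i_{(2)}$ is in question are $i=2,3$, and the dual degrees $6,5$.

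Sarnak and Xue \cite{SX} predicted that cohomology away from the middle degree grows more slowly than $V$ by a definite power. Marshall \cite{Ma} proved that $h^2_{(2)},h^3_{(2)}\ll_\epsilon V^{8/15+\epsilon}$ for the principal congruence subgroups of a fixed lattice, when the level is composed of primes split in $E$. He conjectured that the exponent $8/15$ is sharp in degree 3, and that the correct exponent in degree 2 is $2/5$. His method was extended to other unitary groups by Marshall and Shin \cite{MS}, Gerbelli-Gauthier \cite{GG}, and Dalal and Gerbelli-Gauthier \cite{DG}. Dalal, Gerbelli-Gauthier and Marshall \cite{DGM} then proved a uniform bound for fixed vectors on $p$-adic $GL_N$, which is the kind of local input that \cite{Ma} lacked for the exponent $2/5$ at split primes. These works concern principal congruence subgroups of a fixed group. We remove every hypothesis on the subgroup, allow the field to vary, and find the exact maximal order of growth.

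\begin{theorem}\label{main}
There is an absolute constant $C$ such that every lattice $\Gamma\subset SU(2,2)$ of $\Q$-rank two satisfies
\[
h^3_{(2)}(\Gamma)\le C\,V^{8/15},\qquad h^2_{(2)}(\Gamma)\le V^{2/5}\exp\Big(\frac{C\log V}{\log\log V}\Big).
\]
\end{theorem}

A more precise form is given in Theorem \ref{precise}. In view of the first bound, one might expect that $h^2_{(2)}\ll V^{2/5}$. This is false, and neither bound can be improved.

\begin{theorem}\label{lower}
There is an absolute constant $c>0$ with the following property. For every $E$, there are two sequences of congruence subgroups of $G(\Q)$, with $V\to\infty$, along which respectively
\[
h^3_{(2)}(\Gamma)\gg_E V^{8/15}\qquad\text{and}\qquad h^2_{(2)}(\Gamma)\ge V^{2/5}\exp\Big(\frac{c\log V}{\log\log V}\Big).
\]
\end{theorem}

We do not treat the inner forms of $G$. Like \cite{Ma}, we use Mok's classification \cite{Mo}, and we use Arthur's classification for orthogonal groups through \cite{BLMM}. See \cite{AGIKMS} for the dependence of these on the twisted weighted fundamental lemma.

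\subsection{Outline of proof}

The argument of \cite{Ma} bounds the fixed vectors in each Arthur packet, and then sums over packets. We sum first.

\noindent{\bf Step 1:} Bound the total contribution of the packets of a given type by the value of an explicit distribution on the level subgroup.

\noindent{\bf Step 2:} Bound this value in terms of the volume of the level subgroup alone.

In degree 3 we start from the character identity used in \cite{Ma}. Its average against the Plancherel measure of $U(2)$ is a positive measure on the set of $g\in U(4)(\Q_p)$ for which $g-1$ has rank two. In degree 2 we use theta series, as Cossutta and Marshall did in \cite{CM}. The main distribution there is the Fourier transform of the invariant measure on decomposable vectors in $\wedge^2\Q_p^6$.

After passing to the Lie algebra, Step 2 becomes an inequality like Oberlin's affine curvature condition \cite{Ob}. We prove it by analytic interpolation, following the proofs of the restriction theorem by Stein and Strichartz \cite{St}. The analytic families are complex powers of the determinant and the Pfaffian. In degree 3 the inequality improves by a power of $p$ unless the level at $p$ is essentially principal, and this is what removes the $\epsilon$.

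\section{Fourier restriction on $p$-adic Lie algebras}

\subsection{Notation}

The letters $C$ and $\delta$ denote positive absolute constants that may change from line to line, and $p_0$ is a large absolute constant. Implied constants are absolute unless we say otherwise. Let $-D$, $h_E$ and $\eta$ be the discriminant, class number and quadratic character of $E$. Let $t(n)$ be the number of primes dividing $n$. At a prime $p$ we put $\ff=\ff_p=|D|_p^{-1}$ and $|x|=|x\bar x|_p^{1/2}$ for $x\in E_p$, and we let $\e$ be the standard character of $\Q_p$. A subscript $p$ on an algebraic group denotes its $\Q_p$-points.

The group $U(4)$ preserves the antidiagonal hermitian form $J$ on $E^4$. Its center is $Z=U(1)$, and $Z(p^m)$ is the subgroup of $Z(\Z_p)$ of elements congruent to $1$ modulo $p^m$. The Lie algebras are $\fu=\g\oplus\fz$. We also have $G=\mathrm{Spin}(M)$ for a rational quadratic space $(M,Q)$ of signature $(4,2)$.

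Nondegenerate subspaces of $\fu_p$ carry the measure that is self-dual for $\e(\tr XY)$, and dual lattices are denoted by a star. Reductive subgroups of $U(4)_p$, as well as $SO(M)_p$, carry the corresponding Haar measures.

\subsection{The cone of rank two}

Let $\fs_n$ be the space of skew-hermitian $n\times n$ matrices over $E_p$. We identify $\fu_p$ and its dual with $\fs_4$ by $X\mapsto JX$ and $\xi\mapsto\xi J$. This preserves determinants, measures and the pairing. We write $(A,B,A')$ for the element $\left(\begin{smallmatrix}A&B\\-B^*&A'\end{smallmatrix}\right)$ of $\fs_4$.

The matrices of rank two form a submanifold of codimension 4. The determinant vanishes on it to order two, and induces a nondegenerate quadratic form on each normal space. Let $\mu_0$ be the quotient of Haar measure by the self-dual measures of these forms. Computing with Schur complements, and then along adjoint orbits, gives
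\begin{align}
\mu_0(f)&=\iint f(-BA'^{-1}B^*,B,A')\,|\det A'|^{-2}\,dB\,dA'\label{mu1}\\
&=\sum_P\int_{U(4)_p/(U(P)\times U(P^\perp))}\int_{\fu(P)}f(gYg^{-1})\,|\det(Y|P)|^2\,dY\,dg.\label{mu2}
\end{align}
Here $P$ runs over the orbits of nondegenerate planes in $E_p^4$. For \eqref{mu2}, note that the Jacobian of $(g,Y,Y')\mapsto g(Y\oplus Y')g^{-1}$ at $Y'=0$ is $|\det(Y|P)|^4$.

\subsection{A functional equation}

In this subsection $L$ and $\epsilon$ are Tate's local factors, and $\sigma=\re s$. For $\chi\in\{1,\eta\}$ and $f\in C_c^\infty(\fs_2)$, put
\[
R^\chi_s(f)=\frac1{L(s+1,\chi)L(s+2,\chi\eta)}\int\chi(\det Y)|\det Y|^sf(Y)\,dY.
\]
The determinant on $\fs_2$ is a quaternary quadratic form with discriminant character $\eta$. By the functional equation of a quadratic form \cite{RS}, $R_s^\chi$ is entire, and for $\sigma<-1$
\begin{equation}\label{RS}
R^\chi_s(f)=c_\chi(s)\int\chi\eta(\det Y)|\det Y|^{-s-2}\hat f(Y)\,dY.
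\end{equation}
Here $c_\chi(s)^{-1}$ is $\epsilon(s+1,\chi)\epsilon(s+2,\chi\eta)L(-s,\chi)L(-1-s,\chi\eta)$ times a constant of modulus one. In particular,
\begin{equation}\label{csize}
|c_\eta(s)|\asymp\ff^{\sigma+1/2},\qquad|c_1(s)|\asymp\ff^{\sigma+3/2}\qquad(\sigma\le-2).
\end{equation}

For $f\in C_c^\infty(\fs_4)$ we define the following analogues of Gindikin's Riesz distributions:
\begin{align*}
I_\chi(s,f)&=\int|\det A|^s\int R^\chi_s\big(f(A,B,\,\cdot-B^*A^{-1}B)\big)\,dB\,dA,\\
I'_\chi(s,f)&=\int\chi\eta(\det A')|\det A'|^s\int R^\eta_s\big(f(\cdot-BA'^{-1}B^*,B,A')\big)\,dB\,dA'.
\end{align*}
When $\sigma>-1$, each of these is $\int\pm|\det X|^sf(X)\,dX$ divided by two $L$-factors. The sign depends on $X$, and is always $+$ for $I_1$.

\begin{lemma}\label{FE}
Both integrals are holomorphic for $\sigma>-5/2$. The two expressions
\[
\Phi_\chi(s,f)=c_\chi(-4-s)\,I'_\chi(s,\hat f)=c_\eta(s)\,I_\chi(-4-s,f)
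\]
agree for $|\sigma+2|<1/2$, and so define an entire function, periodic in $\operatorname{Im}s$. Moreover
\[
\Phi_\eta(-2,f)=c_\eta(-2)^2\mu_0(\hat f)\qquad\text{and}\qquad\mu_0(\hat f)=\mu_0(f).
\]
\end{lemma}

\begin{proof}
Let $f_1$ and $f_2$ be the partial Fourier transforms of $f$ in $A'$ and in $(B,A')$. Put
\[
\mathcal G_1(A,A')=\int f_1\,\e(\tr A'B^*A^{-1}B)\,dB,\qquad\mathcal G_2(A,A')=\int f_2\,\e(-\tr ABA'^{-1}B^*)\,dB.
\]
The two quadratic forms in $B$ are dual up to sign. They come from hermitian forms of rank 4 and square determinant, so they are hyperbolic. Weil's formula for the Fourier transform of a Gaussian therefore gives $\mathcal G_1=|\det A/\det A'|^2\mathcal G_2$. By \eqref{RS}, both $I'_\chi(s,\hat f)/c_\eta(s)$ and $I_\chi(-4-s,f)/c_\chi(-4-s)$ are equal to
\begin{equation}\label{mixed}
\iint\chi\eta(\det A')|\det A'|^s|\det A|^{-s-2}\,\mathcal G_2(A,A')\,dA\,dA',
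\end{equation}
integrated in the two possible orders.

We check that \eqref{mixed} converges absolutely, allowing constants to depend on $p$ and $f$. The function $\mathcal G_2$ has bounded support. Let $a_1\ge a_2$ and $b_1\ge b_2$ be the absolute values of the elementary divisors of $A$ and $A'$. The standard bound for Gauss sums gives
\[
\mathcal G_2\ll\prod_{i,j}\min(1,b_j/a_i)\le(b_2/a_1)(b_2/a_2)^{1/2}.
\]
The set of $A$ with given $a_1,a_2$ has measure $\ll a_1^3a_2$, and likewise for $A'$. Thus \eqref{mixed} is dominated by $\sum a_1^{-\sigma}a_2^{-\sigma-3/2}b_1^{\sigma+3}b_2^{\sigma+5/2}$, which converges for $|\sigma+2|<1/2$.

The outer integrands of $I_\chi$ and $I'_\chi$ are entire and periodic in $s$. Their suprema on a vertical line are integrable if $\sigma>-1$ or $|\sigma+2|<1/2$, and hence also in between by the maximum principle. This gives the holomorphy. Finally, \eqref{RS} shows that $R^\eta_{-2}$ is $c_\eta(-2)$ times evaluation at $0$. The last two assertions follow from \eqref{mu1} and its analogue with $A$ in place of $A'$.
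\end{proof}

\subsection{Restriction inequalities}

We call a lattice $\Lambda\subset\g_p$ \emph{principal} if $p\nmid6D$ and $\Lambda=p^e\g_0$, where $\g_0$ is the Lie algebra of a reductive $\Z_p$-model of $G$. In this case $\vol(\Lambda)=p^{-15e}$.

\begin{prop}\label{lattice}
If $\Lambda$ is principal, then $\mu_0(\Lambda^*+\fz_p)=L_p(1,\eta)(1+O(p^{-2}))\,p^{8e}$. For every other lattice $\Lambda\subset\g_p$, we have
\[
\mu_0(\Lambda^*+\fz_p)\ll p^{-\delta}\vol(\Lambda)^{-8/15}.
\]
\end{prop}

\begin{proof}
If $\xi+z$ is singular with $z\in\fz_p$, then $-z$ is an eigenvalue of $\xi$. We may therefore replace $\fz_p$ by a large lattice in it, and in the principal case by $p^{-e}\fz(\Z_p)$. As $\mu_0$ is homogeneous of degree 8, the first assertion reduces to computing $\mu_0(\fs_4(\Z_p))$. Substituting $B=xA'$ in \eqref{mu1} shows that this is the product of $\int_{\fs_2(\Z_p)}|\det A'|^2dA'$ and the volume of the Grassmannian of planes in $E_p^4$. Up to $O(p^{-2})$, these are $1-1/p$ and $1+(1+\eta(p))/p$.

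In general, let $r(\xi)$ be the largest absolute value of an eigenvalue of $\xi\in\g_p$, and let $r$ be its maximum on $\Lambda^*$. Since $\tr\xi=0$, every $z$ is at distance $\gg r(\xi)$ from some eigenvalue. For $|z|\le r(\xi)$ we apply H\"older's inequality to the other three factors of $\det(\xi+z)$, and for larger $z$ we have $|\det(\xi+z)|=|z|^4$. This gives
\[
\int_{\fz_p}|\det(\xi+z)|^{-3/10}dz\ll r(\xi)^{-1/5}.
\]
We have $r(\xi)=\max|e_i(\xi)|^{1/i}$, where the $e_i$ are the coefficients of the characteristic polynomial. A polynomial $F$ of degree at most $i\le4$ satisfies $\int_{\Z_p^{15}}|F|^{-1/(5i)}\ll\|F\|^{-1/(5i)}$, where $\|F\|$ is the Gauss norm. (Factor $F$ in one variable, use H\"older's inequality, and induct.) Hence the mean of $r(\xi)^{-1/5}$ over $\Lambda^*$ is $\ll r^{-1/5}$.

Let $\hat f$ be the characteristic function of the sum of $\Lambda^*$ and a large lattice in $\fz_p$, so that $\|f\|_1=1$. By \eqref{csize}, $\Phi_\eta(s,f)$ is $\ll\ff^{-16/5}\vol(\Lambda^*)r^{-1/5}$ on $\sigma=-3/10$, and $\ll\ff^{-7/2}$ on $\sigma=-4$. At $s=-2$ its modulus is $\asymp\ff^{-3}\mu_0(\hat f)$. The three lines theorem gives
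\[
\mu_0(\Lambda^*+\fz_p)\ll\ff^{-1/5}\big(\vol(\Lambda^*)r^{-1/5}\big)^{20/37}=\ff^{-1/5}\vol(\Lambda^*)^{8/15}\Big(\frac{\vol(\Lambda^*)}{r^{15}}\Big)^{4/555}.
\]
The Gram determinant of the trace form shows that $\vol(\Lambda^*)\ll r^{15}$, with constant 1 for odd $p$. The ratio of the two sides lies in $p^{\Z/12}$. We are therefore done unless $p\nmid6D$ and $\vol(\Lambda^*)=r^{15}$, and we show that $\Lambda$ is then principal.

Choose a finite extension $F'/\Q_p$ that splits $E$ and contains an element $\alpha$ with $|\alpha|=1/r$. Let $\mathfrak o$ be its ring of integers, and put $\mathcal J=\alpha\mathfrak o\Lambda^*+\mathfrak o\subset M_4(F')$. This lattice is self-dual for the trace form, and $\tr x^3$ is integral on it. By polarization it is closed under $(x,y)\mapsto xy+yx$. The ring it generates is then spanned by the ordered squarefree monomials in a basis, and so is an order. The trace form is integral on this order, which must therefore equal $\mathcal J$. Being self-dual, it is isomorphic to $M_4(\mathfrak o)$. As $\mathfrak{sl}_4(\mathfrak o)$ is perfect, $\mathfrak o[\Lambda^*,\Lambda^*]=\alpha^{-1}\mathfrak o\Lambda^*$, so we may take $\alpha\in\Q_p$. Now $\alpha\Lambda^*$ and $1$ span a maximal order of $M_4(E_p)$ that is stable under the involution. This order defines a reductive model with $\g_0=\alpha\Lambda^*$, and $\Lambda=\alpha\g_0$.
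\end{proof}

We pair $\mathfrak{so}(M_p)$ with $\wedge^2M_p$ by $\langle X,x\wedge y\rangle=(Xx,y)$. Give $M_p$ its self-dual measure, and $SL_2(\Z_p)$ volume one. Let $\mu'$ be the quotient measure on the set of decomposable vectors $x\wedge y$, viewed as $M_p^2/SL_2(\Q_p)$.

\begin{prop}\label{sets}
Let $S$ be a finite set of primes, and let $X,Y$ be independent uniform points of a compact open set $\Omega$.
\begin{enumerate}[(a)]
\item If $\Omega\subset\prod_S\fu_p$ and $0<\lambda<1$, then
\[
\EE\prod_S|\det(X_p-Y_p)|^{-\lambda}\le C_\lambda^{|S|}\Big(\vol(\Omega)\prod_S\ff_p^3\Big)^{-\lambda/4}.
\]
\item If $\Omega\subset\prod_S\mathfrak{so}(M_p)$, then $\int|\EE\,\e(\langle X,\xi\rangle)|^2d\mu'(\xi)\le C^{|S|}\vol(\Omega)^{-2/5}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f$ be the density of $X-Y$, so that $\|f\|_1=1$ and $\|\hat f\|_1=\vol(\Omega)^{-1}$. For (a), apply the tensor product of the families $\Phi_1$ to $f$, and write $\ff=\prod_S\ff_p$. Up to factors $C_\lambda^{|S|}$, the result is at most $\ff^{-5/2}\|\hat f\|_1$ on $\sigma=0$ and $\ff^{-7/2}$ on $\sigma=-4$. At $s=\lambda-4$ it is $\ff^{\lambda-7/2}$ times the expectation. Now apply the three lines theorem.

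For (b), choose a basis of $M_p$. Changing to the coordinate measures multiplies both sides by the same factor. On alternating $6\times6$ matrices consider the distribution
\[
T_s=|\Pf|^s/\big(\zeta_p(s+1)\zeta_p(s+3)\zeta_p(s+5)\big).
\]
By \cite{Ig}, its value on the standard lattice is $(\zeta_p(1)\zeta_p(3)\zeta_p(5))^{-1}$, and $\widehat T_s=T_{-5-s}$. The Pfaffian is a submersion in rank at least 4, is locally a quadratic form in six variables in rank 2, and is homogeneous. Hence $T_s$ is holomorphic for $\sigma>-3$, and so entire by the functional equation. It also follows that $T_{-3}$ is supported in rank at most 2. It transforms under $GL_6$ like $\mu'$, and not like the point mass at $0$, so it is a multiple of $\mu'$. Evaluation on the standard lattice shows that the multiple is $\asymp1$. We conclude by applying the three lines theorem to $(\otimes_ST_s)(\hat f)$ on $-5\le\sigma\le0$.
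\end{proof}

We apply Proposition \ref{sets} through the Cayley transform $c(X)=(1+X/2)(1-X/2)^{-1}$. It satisfies
\begin{equation}\label{cay}
c(X)-c(Y)=(1-X/2)^{-1}(X-Y)(1-Y/2)^{-1}.
\end{equation}

\begin{lemma}\label{cayley}
For $p\in S$ let $\mathcal K_p$ be a compact open subgroup of $U(4)_p$ or $SO(M)_p$ that preserves a lattice $L_p$, and is parahoric if $p>p_0$. Let $K\subset\prod_S\mathcal K_p$ be an open subgroup. There is a compact open set $\Omega$ in the Lie algebra, with $\vol(\Omega)\ge C^{-|S|}\vol(K)$, such that $1-X_p/2\in GL(L_p)$ and $c(X)^{-1}c(Y)\in K$ for all $X,Y\in\Omega$. Every finite-dimensional smooth representation $\rho$ of $K$ satisfies
\[
\dim\rho^K\le\EE_{X,Y\in\Omega}\tr\rho(c(X)^{-1}c(Y)).
\]
\end{lemma}

\begin{proof}
For $p\le p_0$, shrink $\mathcal K_p$ and $K$ by a bounded index so that they act trivially on $L_p/2pL_p$. For $p>p_0$, the reduction of $\det(1+k)$ is a nonzero function of bounded degree on the connected reductive quotient of $\mathcal K_p$. In either case, at least half of the $k\in\mathcal K_p$ satisfy $(1+k)/2\in GL(L_p)$. By averaging, this holds at all $p\in S$ on a proportion at least $2^{-|S|}$ of some coset $gK$. Let $\Omega$ be the preimage of this subset under $c$, which preserves measure on it. The expectation is the squared Hilbert--Schmidt norm of $\EE\,\rho(g^{-1}c(X))$, and this operator is the identity on $\rho^K$.
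\end{proof}

\section{Application of the global classification}

\subsection{Level subgroups}

Let $K\subset G(\A_f)$ be a compact open subgroup, and let $\Gamma=G(\Q)\cap K$. By strong approximation, and because the Tamagawa number of $G$ is one, $V\vol(K)$ is an absolute constant.

The group $K$ need not be a product. Let $K_p$ be its projection to $G_p$. Let $K^{(p)}$ be the projection to $G_p$ of the subgroup of elements that are trivial at all primes less than $p$. Then $\vol(K)=\prod\vol(K^{(p)})$.

Let $S$ be the set of primes $p$ such that $p\le p_0$, or $p\mid D$, or $K\cap G_p$ is not hyperspecial. Thus $K=K_S\times\prod_{p\notin S}K_p$. A compact open subgroup of $G_p$ is \emph{of principal type} if $p>p_0$ and the logarithms of its topologically unipotent elements span a principal lattice. Let $T\subset S$ be the set of $p$ for which $K^{(p)}$ is not of principal type.

A hyperspecial subgroup has volume $1+O(p^{-2})$, and at most $1$. It is generated by its pro-$p$ subgroups, so its proper open subgroups have index at least $p$. Any other parahoric has reductive quotient of dimension $d\le10$, and volume $\asymp p^{(d-15)/2}\le p^{-5/2}$. Hence every compact open subgroup that is not hyperspecial has volume $\ll1/p$.

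\begin{lemma}\label{sizeS}
We have $|S|\ll\log V/\log\log V$.
\end{lemma}

\begin{proof}
We have $V\asymp[\prod K_p:K]\prod\vol(K_p)^{-1}$. Let $p\in S$ exceed $p_0$. If $K_p$ is not hyperspecial, then $\vol(K_p)\ll1/p$. If it is, then its nontrivial quotient $K_p/(K\cap G_p)$ has order divisible by $p$, and this order divides $[\prod K_p:K]$. Thus $\prod_S(p/C)\ll V$.
\end{proof}

\subsection{Reduction of Theorem \ref{main} to Arthur packets}\label{red}

\begin{theorem}\label{precise}
If $\Gamma=G(\Q)\cap K$, then
\[
h^3_{(2)}(\Gamma)\ll V^{8/15}\prod_{p\in T}Cp^{-\delta},\qquad h^2_{(2)}(\Gamma)\ll C^{|S|}V^{2/5}.
\]
\end{theorem}

We first deduce Theorem \ref{main}. Let $\Gamma'$ be commensurable with $G(\Z)$, and put $\Gamma=\Gamma'\cap G(\Q)$. The congruence kernel of $G$ is central \cite{Ra}, and is therefore trivial by \cite{PR} because $SU(2,2)$ is not simply connected. Hence $\Gamma=G(\Q)\cap K$, where $K$ is the closure of $\Gamma$.

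We bound $[\Gamma':\Gamma]$ as in \cite{BP}. The image of $\Gamma'$ in the adjoint group lies in $G^{\rm ad}(\Q)$. This gives a map $\Gamma'\to H^1(\Q,Z\cap G)$, whose kernel contains $\Gamma$ with index at most 4. The group $\Gamma'$ normalizes every $K^{(p)}$. If $p\notin T$ it therefore preserves $\g_0$, so its classes are unramified at $p$. As $Z\cap G$ is an extension of $\Z/2$ by $\Z/2$, there are at most $4^{|T|+1}$ such classes. Thus $V(\Gamma)\ll4^{|T|}V(\Gamma')$, while $h^i_{(2)}(\Gamma')\le h^i_{(2)}(\Gamma)$. Theorem \ref{main} follows from Lemma \ref{sizeS} and the fact that $\prod_TCp^{-\delta}$ is bounded independently of $T$.

We turn to Theorem \ref{precise}. The space attached to $\Gamma$ is a connected component of the adelic quotient of $U(4)$ at some level containing $K$. We extend harmonic forms by zero, and decompose them using Matsushima's formula \cite{BG} and the decomposition of the discrete spectrum into Arthur packets \cite{Mo}. We use the notation of \cite[\S2]{Ma} for parameters, with the standard base change. Thus $\nu(n)$ is the $n$-dimensional irreducible representation of $SL(2,\C)$.

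Suppose that $\pi\in\Pi_\psi$ is cohomological, and that the restriction of $\psi$ to $SL(2,\C)$ is $\bigoplus\nu(n_i)$. By \cite{AMR}, $\pi_\infty$ is a module $A_{\mathfrak q}$ with Levi subgroup $\prod U(a_i,b_i)$, where $a_i+b_i=n_i$. By \cite{VZ}, its cohomology begins in degree $4-\sum a_ib_i$ and lies in degrees of that parity. Listing the possibilities gives the following, where $\chi,\chi'$ are characters and $\phi$ is a generic elliptic parameter of rank two.
\begin{enumerate}[(a)]
\item $H^3$ comes from $\psi^N=\nu(2)\boxtimes\chi\boxplus\phi$.
\item $H^{1,1}$ comes from $\psi^N=\nu(2)\boxtimes\phi$ and $\psi^N=\nu(4)\boxtimes\chi$.
\item $H^{2,0}$ and $H^{0,2}$ come from $\psi^N=\nu(3)\boxtimes\chi\boxplus\chi'$.
\end{enumerate}
These cases are bounded in Sections \ref{secA}, \ref{secB} and \ref{secC} respectively.

\section{The case $\psi^N=\nu(2)\boxtimes\chi\boxplus\phi$}\label{secA}

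\subsection{Averaging the local packets}

Let $H$ be the quasi-split group $U(2)$. For a tempered parameter $\phi$ of $H_p$, let $\Pi(\phi)$ be the direct sum of the members of the packet of $\psi=\nu(2)\boxplus\phi$. For $f\in C_c^\infty(U(4)_p)$, let $f'$ be a transfer of $f$ to $H\times H$, and put $f^\flat(h)=\int_{H_p}f'(h_1,h)\,dh_1$. As in \cite[\S4]{Ma}, the character identity \cite[Theorem 3.2.1(b)]{Mo} at $s=s_\psi$ reads
\begin{equation}\label{charid}
\tr\Pi(\phi)(f)=f^\flat(\phi),
\end{equation}
where the right hand side is the stable trace. Define a positive measure on $U(4)_p$ by
\begin{equation}\label{mu}
\mu(f)=\sum_P\int_{U(4)_p/(U(P)\times U(P^\perp))}\int_{U(P)}f(ghg^{-1})\,|\det(1-h|P)|^2\,dh\,dg.
\end{equation}

\begin{lemma}\label{descent}
We have $f^\flat(1)=\mu(f)$.
\end{lemma}

\begin{proof}
Weyl's integration formula expresses $f^\flat(1)$ in terms of the stable orbital integrals of $f'$ at $\gamma=(\gamma_1,1)$, where $\gamma_1$ is regular semisimple and has no eigenvalue $1$. Such a $\gamma$ is $(U(4),H\times H)$-regular. By \cite[Lemma 2.4.A]{LS}, its stable orbital integral is
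\[
\sum_g\Delta(\gamma,g)\,e(g)\,O_g(f).
\]
Here $g$ runs over the classes that act as a stable conjugate of $\gamma_1$ on a plane $P$ and trivially on $P^\perp$, and $e(g)$ is the Kottwitz sign of $U(P^\perp)$. Our measures on the centralizers are compatible under inner twisting, as required.

If $P^\perp$ is isotropic, then $g$ and $\gamma$ lie in a common Levi subgroup $H_p\times E_p^\times$, on which the endoscopic datum is trivial. Descent to this Levi subgroup leaves only the discriminant factor, so $\Delta(\gamma,g)=|\det(1-\gamma_1)|^2$. Within a stable class, $\Delta$ is proportional to $\eta(\operatorname{disc}P^\perp)$, and so is $e(g)$. Hence $\Delta(\gamma,g)e(g)=|\det(1-\gamma_1)|^2$ for every $g$. Weyl's formula on the groups $U(P)$ now gives \eqref{mu}.
\end{proof}

By the Plancherel formula for $H_p$, it follows that every compact open subgroup $\tK$ of $U(4)_p$ satisfies
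\begin{equation}\label{planch}
\mu(\tK)/\vol(\tK)=\int\dim\Pi(\phi)^{\tK}\,d\mu_{\rm Pl}(\phi),\qquad\mu(g\tK)\le\mu(\tK),
\end{equation}
where $g$ lies in any compact group containing $\tK$. For a compact open subgroup $K\subset G_p$, we define
\[
d_p(K)=L_p(1,\eta)^{-1}\sup_m\frac{\mu(KZ(p^m))}{\vol(KZ(p^m))}=L_p(1,\eta)^{-1}\int\dim\Pi(\phi)^K\,d\mu_{\rm Pl}(\phi).
\]
This can only increase when $K$ is replaced by a subgroup.

\subsection{Controlling a single prime}

\begin{prop}\label{local}
Let $K\subset G_p$ be a compact open subgroup. If $K$ is of principal type, then $d_p(K)\le(1+Cp^{-2})\vol(K)^{-8/15}$. Otherwise $d_p(K)\le Cp^{-\delta}\vol(K)^{-8/15}$.
\end{prop}

Put $\tK=KZ(p^m)$ with $m$ large, and $v=\vol Z(p^m)$. A subscript $u$ denotes the set of topologically unipotent elements. Comparing \eqref{mu2} with \eqref{mu}, we see that the logarithm carries $\mu$ to $\mu_0$ on $\tK_u$, provided that $p>p_0$ or that $K$ acts trivially on a lattice modulo $p^2$. If $\log K_u$ lies in a lattice $\Lambda$, the identity $\mu_0(f)=\mu_0(\hat f)$ then gives
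\begin{equation}\label{unip}
\mu(\tK_u)\le v\vol(\Lambda)\,\mu_0(\Lambda^*+\fz_p).
\end{equation}
If $p\le p_0$, then $K$ has a uniform subgroup of bounded index that acts trivially on a lattice modulo $p^2$, and the logarithm of this subgroup is a lattice \cite[Theorem 3.10, Corollary 7.14]{DDMS}. In this case Proposition \ref{local} follows from \eqref{unip} and Proposition \ref{lattice}.

Now let $p>p_0$, and regard $K$ as a subgroup of $SL_8(\Z_p)$. Let $K^+$ be the group generated by $K_u$, and $\Lambda$ the span of $\log K_u$. For $s\in K$ of finite order prime to $p$, we have an orthogonal decomposition $\Lambda=\Lambda^s\oplus\Lambda_s$ into the kernel and image of $\operatorname{Ad}s-1$. We need two structural facts.

First, by Finis and Lapid \cite[\S4]{FL}, $\Lambda$ is a Lie algebra, and $\log K_u$ is its set of topologically nilpotent elements. By Nori \cite{No}, the reduction of $K^+$ has bounded index in the $\F_p$-points of a connected algebraic group whose Lie algebra is the reduction of $\Lambda$. We count points on this group and on the connected centralizer of $s$ in it. Since fixed points of $s$ lift through pro-$p$ kernels, this gives
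\begin{equation}\label{nori}
\vol(K^+)\asymp\vol(\Lambda),\qquad\vol(Z_{K^+}(s))\gg\vol(\Lambda^s).
\end{equation}

Second, apply the theorem of Larsen and Pink \cite[Theorem 0.2]{LP} to the quotient of $K$ by its maximal normal pro-$p$ subgroup. It gives a subgroup $K^0\supset K^+$ of bounded index, whose image is an extension of a product of simple groups of Lie type in characteristic $p$ by an abelian group $A$ of order prime to $p$. The simple groups act on $A$ by permuting its boundedly many eigenspaces, so they act trivially. It follows that $K^0=K^+Z_{K^0}(s)$ for $s\in K^0$. Moreover, the image of $s$ is conjugate into one of boundedly many diagonalizable groups, namely the products of $A$ with maximal tori. Hence $K^0$ has $O(1)$ classes of such $s$ with a given characteristic polynomial.

\begin{lemma}\label{nonunip}
If $K=K^0$, then $\mu(\tK\setminus\tK_u)\ll v\vol(\Lambda)^{1/2}$.
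\end{lemma}

\begin{proof}
Let $k\in\tK\setminus\tK_u$ with $k-1$ of rank two, and let $k=su$ be its topological Jordan decomposition. Then $1\ne s\in K$. As $\det s=1$, the image $P$ of $s-1$ is a nondegenerate plane, and $u$ is trivial on $P^\perp$. Put $\Lambda_P=\Lambda^s\cap\mathfrak{su}(P)$, and let $\Lambda_{P,n}$ be its set of topologically nilpotent elements. The factor $\det(1-k|P)$ and the Jacobian of conjugation are units, so \eqref{mu} gives, for any $K$,
\begin{equation}\label{classes}
\mu(\tK\setminus\tK_u)\le v\sum_s\vol(K/Z_K(s))\vol(\Lambda_{P,n}).
\end{equation}
The sum is over $K$-conjugacy classes. When $K=K^0$, \eqref{nori} gives $\vol(K/Z_K(s))\ll\vol(\Lambda_s)$.

Let $\mathfrak m$ be the four-dimensional space of elements $a\oplus Y\in\g_p$, with $a$ a scalar on $P$ and $Y\in\fu(P^\perp)$. Let $\Lambda'$ be the orthogonal projection of $\Lambda^s$ to $\mathfrak m$. Then
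\[
\vol(\Lambda)=\vol(\Lambda_s)\vol(\Lambda_P)\vol(\Lambda').
\]
Let $\xi\in(\Lambda^s)^*$ have eigenvalues $a_1,a_2$ on $P$ and $b_1,b_2$ on $P^\perp$. The alternating form $\tr(\xi[X,Y])$ is integral on $\Lambda_s$. Taking its Pfaffian gives
\begin{equation}\label{pf}
\vol(\Lambda_s)\,|a_1-a_2|^\kappa\prod_{i,j}|a_i-b_j|\le1,
\end{equation}
where $\kappa=0$ if $s|P=-1$, and $\kappa=1$ otherwise. On $\mathfrak m$ the product is $|q(\xi)|^2$, where $q=\det(Y-a)$ is a quadratic form with the same self-dual measure as the trace form. The maximum of the product on $\Lambda'^*=(\Lambda^s)^*\cap\mathfrak m$ is therefore at least $\vol(\Lambda')^{-1}$.

If $s|P=-1$, we obtain $\vol(\Lambda_s)\le\vol(\Lambda')$. Since $\vol(\Lambda_P)\le1$, this gives $\vol(\Lambda_s)\vol(\Lambda_P)\le\vol(\Lambda)^{1/2}$. There are $O(1)$ such classes.

Otherwise $\Lambda_P$ has rank one, and the maximum of $|a_1-a_2|$ is $\vol(\Lambda_P)^{-1}$. By Gauss's lemma and \eqref{pf}, we have $\vol(\Lambda_s)\le\vol(\Lambda_P)\vol(\Lambda')$, and so $\vol(\Lambda_s)\le\vol(\Lambda)^{1/2}$. The eigenvalues $\zeta^{\pm1}$ of $s|P$ are roots of unity with $\zeta+\zeta^{-1}\in\Q_p$, so there are $O(p)$ such classes. The elements of $\Lambda_P$ have eigenvalues in $(\zeta-\zeta^{-1})\Q_p$, so $\vol(\Lambda_{P,n})\le1/p$. The lemma follows from \eqref{classes}.
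\end{proof}

\begin{proof}[Proof of Proposition \ref{local} for $p>p_0$]
Suppose that $\Lambda$ is not principal. We may replace $K$ by $K^0$. Combining \eqref{unip}, Proposition \ref{lattice}, Lemma \ref{nonunip} and $\vol(\Lambda)\ll\vol(K)$ gives
\[
d_p(K)\ll p^{-\delta}\vol(K)^{-8/15}+\vol(K)^{-1/2}.
\]
This suffices, because $\vol(K)\ll1/p$.

Next let $\Lambda=p^e\g_0$ with $e\ge1$. Then $K^+=\exp\Lambda$, and $K/K^+$ is a subgroup of $G(\F_p)$ whose order $a$ is prime to $p$. By Jordan's theorem, $a\ll p^3$. In \eqref{classes} we have $\vol(\Lambda_s)\vol(\Lambda_P)=p^{-11e}$, so the sum is at most $(a-1)p^{-11e}$. As $\vol(K)=ap^{-15e}$, we obtain
\[
d_p(K)\vol(K)^{8/15}\le(1+Cp^{-2})a^{-7/15}+2(a-1)a^{-7/15}p^{-4e}.
\]
This is $1+Cp^{-2}$ if $a=1$, and is less than $1$ if $a\ge2$.

Finally, if $e=0$ then $K=G(\Z_p)$ is hyperspecial. The projector onto $K$-fixed vectors is the sum of the twists of the spherical projector of $U(4)_p$ by the characters $\chi\circ\det$ of $U(4)(\Z_p)$. Transfer commutes with these twists, and the integral defining $f^\flat$ kills those with $\chi\ne1$. By \eqref{charid} and the fundamental lemma, $\dim\Pi(\phi)^K$ is $1$ for unramified $\phi$ and $0$ otherwise. Hence $d_p(K)=L_p(1,\eta)^{-1}\vol(H(\Z_p))^{-1}=\zeta_p(2)$.
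\end{proof}

\subsection{Summing over parameters}

We return to $K\subset G(\A_f)$. Twisting by an automorphic character of the determinant does not change the restriction of a form to $G(\A)$, so we may twist each parameter to have $\chi=1$. The infinitesimal character then leaves $O(1)$ possibilities for $\phi_\infty$, all of them discrete. The $\phi_p$ are tempered by Deligne's theorem. We obtain
\begin{equation}\label{h3}
h^3_{(2)}(\Gamma)\ll\sum_\phi\dim\big(\otimes_p\Pi(\phi_p)\big)^K.
\end{equation}

\begin{prop}\label{global}
The sum in \eqref{h3} is $\ll C^{t(D)}L(1,\eta)\prod_pd_p(K^{(p)})$.
\end{prop}

\begin{proof}
It suffices to bound the sum over a finite set of $\phi$. Let $\tH=GU(2)=(GL_2\times E^\times)/\mathbb G_m$. Its representations are pairs $(\sigma,\lambda)$, where $\lambda$ restricts to the central character of $\sigma$. The local packets of $H$ are the multiplicity-free restrictions of these, and each $\phi$ comes from a cuspidal pair \cite[\S11]{Ro}. Here $\sigma$ is holomorphic of bounded weight, and we take $\lambda$ to be trivial on $\R_{>0}$.

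Choose a finite set $S'\supset S$ outside which these pairs are unramified. Let $f$ be the normalized characteristic function of $\tK=K_{S'}\prod_{S'}Z(p^m)$, with $m$ large. By \eqref{charid}, the term of $\phi$ in \eqref{h3} is $f^\flat(\phi_{S'})$. This stable trace is nonnegative on the whole tempered dual. It is constant on connected components, because $f^\flat$ may be taken to be supported on compact elements.

Let $\tH(\Z_p)$ be the image of $GL_2(\Z_p)\times\mathcal O_{E_p}^\times$, and put $H(\Z_p)=H_p\cap\tH(\Z_p)$. For this paragraph we give $\tH(\Z_p)$ volume one. Fix an inertial type $\tau$ for $\sigma$, and the restriction of $\lambda$ to $\widehat{\mathcal O}_E^\times$. By Weinstein \cite[Theorem 1.1]{We}, the number of $\sigma$ of type $\tau$ and bounded weight is $\ll\prod d(\tau_p)$. Here $d(\tau_p)$ is the dimension of the type, or $p-1$ if it is special. There are therefore $\ll h_E\prod d(\tau_p)$ pairs with these invariants. The tempered representations of $\tH_p$ with the same invariants have Plancherel mass $d(\tau_p)$. They form one connected component if $p\nmid D$, and at most two components of equal mass if $p\mid D$. It follows that
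\begin{equation}\label{count}
\sum_{(\sigma,\lambda)}\tr(\sigma,\lambda)(F)\ll2^{t(D)}h_E\,F(1)
\end{equation}
for any test function $F$ on $\prod_{S'}\tH_p$ whose tempered traces are nonnegative and constant on components. The sum is over pairs that are unramified outside $S'$ and have our archimedean types.

Let $n$ be a high power of $\prod_{S'}p$. Let $F$ be the density of the convolution of the measure $f^\flat dh$ with the probability measure on the scalars in $\prod_{S'}(1+n\Z_p)$. Its traces are the stable traces of $f^\flat$, or zero, and
\[
F(1)\ll\varphi(n)f^\flat(1)\prod_{S'}\vol H(\Z_p).
\]
Twisting by Dirichlet characters modulo $n$ of the similitude factor shows that each $\phi$ is counted at least $\varphi(n)/2$ times in \eqref{count}. We have $\vol H(\Z_p)\le L_p(1,\eta)^{-1}$ for $p\nmid D$, and $\vol H(\Z_p)\ll\ff_p^{-1/2}$ for $p\mid D$. By the class number formula and Lemma \ref{descent}, our sum is
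\[
\ll C^{t(D)}L(1,\eta)\,\frac{\mu(\tK)}{\vol(\tK)}\prod_{S'}L_p(1,\eta)^{-1},
\]
where $\mu$ is now the product measure. Once the components of $k\in\tK$ at the primes less than $p$ are fixed, $k_p$ is confined to one coset of $K^{(p)}Z(p^m)$. Fubini's theorem and \eqref{planch} give $\mu(\tK)\le\prod_{S'}\mu(K^{(p)}Z(p^m))$, and the proposition follows.
\end{proof}

We have $L(1,\eta)\ll\log D$, and every prime dividing $D$ lies in $T$. Propositions \ref{local} and \ref{global} therefore prove the first bound of Theorem \ref{precise}.

\section{The case $\psi^N=\nu(2)\boxtimes\phi$}\label{secB}

\begin{prop}\label{h11}
We have $h^{1,1}_{(2)}(\Gamma)\ll C^{|S|}V^{2/5}$.
\end{prop}

For odd $p$, the image of $K_p$ lies in a parahoric of $SO(M)_p$ that preserves a lattice $L=L_p$ with $pL^*\subset L\subset L^*$. Multiplying $Q$ by $p$ exchanges the two Jordan constituents. After rescaling $Q$ by a positive integer, we may therefore assume that the unimodular constituent always has rank at least 3, and that $L=L^*$ for $p\notin S$. Then $Q(L)\subset\Z_p$, and $L$ has a unimodular hyperbolic plane as an orthogonal summand. We arrange these two properties at $p=2$ by shrinking $K$ by a bounded index.

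\subsection{Generators for the Weil representation}

Let $\omega_n=\C[L^*/p^nL]\subset C_c^\infty(M_p)$. This space is stable under $O(L)$. In the Weil representation of $SL_2(\Q_p)$, it is also stable under a conjugate $H_n$ of $SL_2(\Z_p)$ by $\operatorname{diag}(p^n,1)^{\pm1}$.

\begin{lemma}\label{gen}
There are $O(L)\times H_n$-stable subspaces $\omega_n'\subset\omega_n$, $n\ge0$, that together generate $C_c^\infty(M_p)$ under $SL_2(\Q_p)$. For $n\ge1$, the virtual representation $\omega_n-p\,\omega_{n-1}$ of $O(L)$ is a true representation, and contains $\bigoplus_{j\le n}\omega'_j$.
\end{lemma}

\begin{proof}
For $n\ge1$, consider the following $p+1$ subspaces of $\omega_n$:
\[
\e(ap^{-n}Q)\,\omega_{n-1}\quad(0\le a<p),\qquad\C[pL^*/p^nL].
\]
They are translates of $\omega_{n-1}$ under $SL_2(\Q_p)$. Let $N_n$ be the orthogonal complement of their sum, and put $N_0=\omega_0$. Let $\omega'_n$ be the largest $H_n$-stable subspace of $N_n$. Every function is a dilate of an element of some $\omega_n$, so the $\omega'_n$ generate by induction.

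When $n=1$ the subspaces are linearly independent. Indeed, the hyperbolic plane shows that on each coset $x+L$, the function $Q-Q(x)$ takes every value modulo $p$ at points outside $pL^*$. Thus $N_1=\omega_1-(p+1)\omega_0$.

When $n\ge2$ we have $\omega_n=\bigoplus\omega_n[x,y]$, with $x,y\in L^*/pL^*$. Here $x$ records the support, and $y$ the character by which translations by $p^{n-1}L$ act. The $p+1$ subspaces are given by $y=ax$ and by $x=0$, and $\omega_n[0,0]\simeq\omega_{n-2}$. Hence $N_n=\omega_n-(p+1)\omega_{n-1}+p\,\omega_{n-2}$. Summing gives $\sum_{j\le n}N_j=\omega_n-p\,\omega_{n-1}$.
\end{proof}

The next lemma counts orbits through the average size of a kernel, an idea developed for Lie algebras by Rossmann \cite{Ros}.

\begin{lemma}\label{orbits}
For every $n\ge1$, we have $\dim\big(\bigotimes_S(\omega_n-p\,\omega_{n-1})\big)^{K_S}\ll C^{|S|}V^{2/5}$.
\end{lemma}

\begin{proof}
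Apply Lemma \ref{cayley} to the image of $K_S$ in $\prod_SSO(M)_p$, whose volume is $\gg2^{-|S|}V^{-1}$. By \eqref{cay}, the trace of $c(X)^{-1}c(Y)$ on $\omega_n$ is the size of the kernel of $X-Y$ on $L^*/p^nL$. This equals
\[
\int_{L^*}\int_{p^{-n}L^*}\e(\langle X-Y,x\wedge y\rangle)\,dy\,dx.
\]
If a decomposable $\xi$ is primitive in $p^{j-n}\wedge^2L^*$ with $j\ge0$, the fiber of $(x,y)\mapsto x\wedge y$ over $\xi$ has measure $1+p+\dots+p^j$. The trace on $\omega_n-p\,\omega_{n-1}$ is therefore
\[
\int_{p^{-n}\wedge^2L^*}\e(\langle X-Y,\xi\rangle)\,d\mu'(\xi).
\]
Take the product over $S$, average over $X,Y\in\Omega$, and apply Proposition \ref{sets}(b).
\end{proof}

\subsection{Summing over parameters}

In case (b) of Section \ref{red}, the central character of $\pi$ is the square of an automorphic character of $U(1)$, as one checks at the unramified places. Hence $-1\in G_p$ acts trivially on $H^{1,1}_{(2)}$ for every $p$. We may therefore enlarge $K$ to contain these elements, so that $\Gamma$ maps onto a congruence subgroup of $SO(M)$.

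By the main theorem of \cite{BLMM}, in signature $(4,2)$ and codimension one, the primitive part of $H^{1,1}_{(2)}$ is spanned by the projections of the special divisors $[D_x]$, where $x\in M$ and $Q(x)>0$. By Kudla and Millson \cite{KM}, a linear form $\ell$ on $H^2(\Gamma,\C)$ defines an $SL_2(\A_f)$-equivariant map from $C_c^\infty(M\otimes\A_f)^K$ to holomorphic modular forms of weight 3. For $a>0$, the $a$th Fourier coefficient of the image of $f$ is
\[
\sum_{x\in\Gamma\backslash M,\ Q(x)=a}f(x)\,\ell([D_x]).
\]
Witt's theorem and strong approximation for $\mathrm{Spin}(x^\perp)$ give $M\cap Kx=\Gamma x$. The map therefore determines every $\ell([D_x])$.

By Lemma \ref{gen}, such a map is determined by its restrictions to the spaces $(\otimes_p\omega'_{n_p})^K$. Each restriction is a vector-valued form of weight 3 for a conjugate of $SL_2(\Z)$. The space of these forms has dimension $\ll\dim(\otimes_p\omega'_{n_p})^K$. If $p\notin S$, then $K_p$ has $1+p+\dots+p^n$ orbits on $L/p^nL$, so $\omega_n-p\,\omega_{n-1}$ has a single invariant line. Proposition \ref{h11} now follows from Lemmas \ref{gen} and \ref{orbits}.

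\section{The case $\psi^N=\nu(3)\boxtimes\chi\boxplus\chi'$}\label{secC}

Since $11/28<2/5$, the following proposition completes the proof of Theorem \ref{precise}.

\begin{prop}\label{h20}
For every $\epsilon>0$, we have $h^{2,0}_{(2)}(\Gamma)=h^{0,2}_{(2)}(\Gamma)\ll_\epsilon C_\epsilon^{|S|}V^{11/28+\epsilon}$.
\end{prop}

The representations $\pi_\infty$ in question are twists of theta lifts from $U(1)$, and have rank one in the sense of Howe. By the theory of Howe and Li (\cite{Li}; see also \cite[\S3]{CZ}), a discrete automorphic representation with such a component has multiplicity one. It is the twist, by an automorphic character, of the theta lift of an automorphic character $\lambda$ of the unitary group of a skew-hermitian line over $E$. There are $O(1)$ choices for $\lambda_\infty$, and at most $h_E$ characters $\lambda$ with a given restriction to the maximal compact subgroup. It follows that
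\begin{equation}\label{weil}
h^{2,0}_{(2)}(\Gamma)\ll h_E\sum\dim\big(\otimes_p\varpi_p\big)^K.
\end{equation}
If $p$ is nonsplit, $\varpi_p$ is the Weil representation attached to one of the two skew-hermitian lines, and the sum is over these choices. If $p$ is split, we conjugate $K_p$ into $\mathcal K_p=SL_4(\Z_p)$, and $\varpi_p$ is the space of smooth functions on the primitive vectors of $\Z_p^4$.

\subsection{Controlling a single prime}

Let $p$ be nonsplit, and let $h$ be the skew-hermitian form on $E_p^4$ that defines $\varpi_p$. There is a Witt basis with $h(e_i,f_j)=\delta_{ij}$, and a $K_p$-invariant norm that is diagonal in this basis and satisfies $\|e_i\|\|f_i\|=1$. Let $\mathcal K_p$ be its stabilizer in $G_p$. For odd $p$ we may take $\mathcal K_p$ to be a maximal parahoric. For $p=2$ we first shrink $K$ by a bounded index.

For odd $p$, split or not, put $m_0=0$ if $\mathcal K_p$ is hyperspecial and $m_0=1$ otherwise. For $p=2$ let $m_0$ be a large absolute constant.

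\begin{lemma}\label{filt}
The representation $\varpi_p$ is an increasing union of $\mathcal K_p$-stable subspaces $\varpi_{p,m}$, $m\ge m_0$, with the following properties.
\begin{enumerate}[(a)]
\item We may extend $\varpi_{p,m}$ to $\mathcal K_pZ(p^m)$ so that $Z(p^m)$ acts trivially, and then
\[
|\tr\varpi_{p,m}(k)|\le\min(p^{4m},|\det(1-k)|^{-1}).
\]
\item Every irreducible constituent $\rho$ of $\varpi_{p,m}/\varpi_{p,m-1}$ satisfies $\dim\rho\gg p^{7m/4}\vol(\mathcal K_p)$. Here $\varpi_{p,m_0-1}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (b) is trivial for $m=m_0$, so we assume $m>m_0$ when proving it.

If $p$ is split, let $\varpi_{p,m}$ consist of the functions defined modulo $p^m$. Part (a) follows by counting fixed points. A constituent $\rho$ as in (b) is nontrivial on the congruence subgroup of level $p^{m-1}$, which is normally generated by elementary matrices. It therefore contains a character of order at least $p^m$ of the unipotent radical $\Z_p^3$ of a maximal parabolic. This character has $\gg p^{3m}$ conjugates.

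If $p$ is nonsplit, put $L_m=\{w:\|w\|^2\le p^m\}$. Realize $\varpi_p$ on functions on the span of $e_1,e_2$. Let $\varpi_{p,m}$ consist of the functions that are supported in $L_m$, and whose Fourier transforms, on the span of $f_1,f_2$, are also supported in $L_m$. When this space is nonzero, it is the irreducible representation of the finite Heisenberg group on $L_m/L_m^\perp$. An element $k$ permutes the lines spanned by the Heisenberg operators, so $|\tr k|^2$ is at most the number of its fixed points on $L_m/L_m^\perp$. As $p^mL_m\subset L_m^\perp$, this proves (a).

For (b), we may assume by symmetry that a function in $\rho$ is nonzero at a point $w_1e_1+w_2e_2$ with $\|w_1e_1\|^2>p^{m-1}$. The Siegel unipotent subgroup of $\mathcal K_p$ consists of the hermitian matrices $(B_{ij})$ with $|B_{ij}|\le\|e_i\|\|e_j\|$, and $\rho$ contains its character $\e(\sum B_{ij}w_i\bar w_j)$. This character determines $w_1\bar w_j$ up to an error less than $p/(\|e_1\|\|e_j\|)$, or a bounded multiple of this if $p=2$. The group $\mathcal K_p$ contains the substitutions
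\[
(w_1,w_2)\mapsto(aw_1,w_2+bw_1),\qquad a\in\Z_p^\times,\quad|b|\le\|e_1\|/\|e_2\|.
\]
These produce $\gg p^{m-1}p^{2m-4}$ distinct characters. If $\mathcal K_p$ is not hyperspecial, we conclude that
\[
\dim\rho/\vol(\mathcal K_p)\gg\max(p^{5/2},p^{3m-5/2})\ge p^{7m/4}.
\]
If $\mathcal K_p$ is hyperspecial, then $\|w_1e_1\|^2=p^m$ and $\|e_i\|\|e_j\|\in p^\Z$, and the same count gives $\gg p^{3m}$ characters.
\end{proof}

\subsection{Summing over parameters}

If $p\notin S$, then by (b) the $K_p$-invariants lie in $\varpi_{p,0}$, and their total dimension over the choices of $\varpi_p$ is one. There are at most $2^{|S|}$ choices at the primes in $S$, and we fix one.

Decompose $\otimes_S\varpi_p$ into graded pieces indexed by $N=\prod_Sp^{m_p}$. An irreducible representation of $\prod_S\mathcal K_p$ with a $K_S$-fixed vector has dimension at most the index of $K_S$. By (b), only those $N$ with $N\le C^{|S|}V^{4/7}$ contribute. There are at most $C_\epsilon^{|S|}V^\epsilon$ of these.

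For each of them, apply Lemma \ref{cayley} to the group $K_S\prod_SZ(p^{m_p})$, which has volume at least $C^{-|S|}(D^{1/2}NV)^{-1}$. By (a), the local traces are at most $p^{4m_p\epsilon}|\det(1-k)|^{-1+\epsilon}$. Equation \eqref{cay} and Proposition \ref{sets}(a) then give
\[
\dim\big(\otimes_S\varpi_{p,m_p}\big)^{K_S}\le C_\epsilon^{|S|}N^{4\epsilon}\big(D^{-5/2}NV\big)^{(1-\epsilon)/4}.
\]
Substituting this in \eqref{weil} and using $h_E\ll D^{1/2}\log D$ proves Proposition \ref{h20}.

\section{Lower bounds}

We now prove Theorem \ref{lower}, allowing implied constants to depend on $E$. Fix a discrete parameter $\phi_\infty$ of $H(\R)$. For each $q\mid D$, fix a parameter $\phi_q$ of $H_q$ whose base change is supercuspidal. Let $n$ be a large odd squarefree product of split primes. Let $\mathcal F(n)$ be the set of global parameters of $H$ with these components that have depth zero at the primes dividing $n$ and are unramified elsewhere. They are all simple.

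Apply the simple trace formula for $H$, with a pseudo-coefficient at infinity, matrix coefficients at the primes $q$, and principal level $n$. For large $n$ only the identity contributes. A depth zero representation of $GL_2(\Q_p)$ has at most $p+1$ independent fixed vectors at level $p$, so
\begin{equation}\label{family}
|\mathcal F(n)|\gg\prod_{p\mid n}\frac{|GL_2(\F_p)|}{p+1}=\prod_{p\mid n}p(p-1)^2.
\end{equation}

Let $\tK(n)\subset U(4)(\A_f)$ have principal level $p$ at each $p\mid n$, a fixed small level at each $q\mid D$, and hyperspecial level elsewhere. Let $\tK^\pm(n)$ be obtained by adjoining $-1$ at each $p\mid n$. Both adelic quotients have $\ll n$ components. These are attached to congruence subgroups of $G(\Q)$, with $V\asymp n^{15}$ and $V\asymp2^{-t(n)}n^{15}$ respectively.

\subsection{Degree three}

\begin{lemma}\label{signs}
We may choose $\phi_q$ so that $\langle s_\psi,\cdot\rangle$ takes both signs on the packet of $\psi=\nu(2)\boxplus\phi_q$.
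\end{lemma}

\begin{proof}
If the sign is constant, then $\tr\Pi(\phi_q)$ is stable. It is also a transfer from a proper elliptic endoscopic group, so it must vanish on the regular elliptic set. Let $\gamma_1,\gamma_2\in H_q$ have distinct characteristic polynomials that are irreducible over $E_q$. At an element matching $(\gamma_1,\gamma_2)$, the character is a nonzero multiple of $\Theta(\gamma_1)+u\Theta(\gamma_2)$, where $|u|=1$ and $\Theta$ is the stable character of $\phi_q$. Thus $|\Theta|$ is constant on such elements.

On $SL_2(\Q_q)$, $\Theta$ is the character of a supercuspidal representation of $GL_2(\Q_q)$. Let $\rho$ be its Jacquet--Langlands transfer. Near the identity $|\Theta|=\dim\rho$. Hence $\rho$ is scalar on the open subgroup generated by the quaternions of norm one that generate a quadratic field other than $E_q$. This holds for only finitely many $\rho$ up to twist, and we avoid these.
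\end{proof}

Take $n=p$ prime, and let $\phi_\infty$ have exponents $\pm3/2$. There are $\gg p$ automorphic characters of $U(1)$ that are trivial at $\infty$ and at each $q\mid D$, at most tamely ramified at $p$, and unramified elsewhere. Let $\chi$ be the base change of one of them, let $\phi\in\mathcal F(p)$, and put $\psi^N=\nu(2)\boxtimes\chi\boxplus\phi$.

The archimedean packet has a member with $H^3\ne0$. The group $\mathcal S_\psi$ is generated by $s_\psi$. By Lemma \ref{signs}, we can therefore satisfy Mok's multiplicity formula with this member at infinity and spherical members away from $pD$. The component at $p$ is induced from $GL_2\times GL_2$, and has at least $p^4(p-1)$ independent fixed vectors at level $p$. By \eqref{family}, the total dimension of $H^3_{(2)}$ at level $\tK(p)$ is $\gg p\cdot p^3\cdot p^5$. Some component thus has $h^3_{(2)}\gg p^8\asymp V^{8/15}$.

\subsection{Degree two}

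Fix a unitary Hecke character $\chi_-$ of $E$ that extends $\eta$ and is unramified away from $D$. Choose $\phi_\infty$ so that $\phi_\infty\otimes\chi_{-,\infty}$ has exponents $\pm1$. For $\phi\in\mathcal F(n)$, put $\psi^N=\nu(2)\boxtimes(\phi\otimes\chi_-)$. The archimedean packet has a member with $H^{1,1}\ne0$. As $\mathcal S_\psi$ is trivial, every member of $\Pi_\psi$ is automorphic.

The component at $p\mid n$ is the Speh representation of a tempered depth zero representation $\sigma$ of $GL_2(\Q_p)$, and $-1$ acts trivially on it. Its space of fixed vectors at level $p$ has dimension $(p^2+1)(p^2+p+1)$ if $\sigma$ is a principal series, and $p^2(p^2+1)$ if $\sigma$ is special. If $\sigma$ is supercuspidal, this space is a nonzero subquotient of the representation of $GL_4(\F_p)$ induced from two copies of a cuspidal representation. The smaller constituent of that representation has dimension $(p-1)(p^3-1)$.

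By \eqref{family}, the total dimension of $H^2_{(2)}$ at level $\tK^\pm(n)$ is $\gg n^7\prod_{p\mid n}(1-1/p)^3$. Some component therefore satisfies
\[
h^2_{(2)}\gg n^6(\log\log n)^{-3}\gg V^{2/5}\,2^{2t(n)/5}(\log\log n)^{-3}.
\]
Let $n$ be the product of the odd split primes up to $x$, and let $x\to\infty$. Then $t(n)\sim\log n/\log\log n$, and Theorem \ref{lower} follows.

\begin{thebibliography}{AGIKMS}

\bibitem[AMR]{AMR} N. Arancibia, C. Moeglin, D. Renard, \emph{Paquets d'Arthur des groupes classiques et unitaires}, Ann. Fac. Sci. Toulouse 27 (2018).

\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.

\bibitem[BLMM]{BLMM} N. Bergeron, Z. Li, J. Millson, C. Moeglin, \emph{The Noether--Lefschetz conjecture and generalizations}, Invent. Math. 208 (2017).

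\bibitem[BG]{BG} A. Borel, H. Garland, \emph{Laplacian and the discrete spectrum of an arithmetic group}, Duke Math. J. 50 (1983).

\bibitem[BP]{BP} A. Borel, G. Prasad, \emph{Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups}, Publ. Math. IH\'ES 69 (1989).

\bibitem[CZ]{CZ} R. Chen, J. Zou, \emph{Arthur's multiplicity formula for even orthogonal and unitary groups}, arXiv:2103.07956.

\bibitem[CM]{CM} M. Cossutta, S. Marshall, \emph{Theta lifting and cohomology growth in $p$-adic towers}, arXiv:1106.2765.

\bibitem[DG]{DG} R. Dalal, M. Gerbelli-Gauthier, \emph{Statistics of cohomological automorphic representations on unitary groups via the endoscopic classification}, arXiv:2212.12138.

\bibitem[DGM]{DGM} R. Dalal, M. Gerbelli-Gauthier, S. Marshall, \emph{Uniform bounds and uncertainty for asymptotics of representations of $p$-adic $GL_N$}, arXiv:2511.11063.

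\bibitem[DDMS]{DDMS} J. Dixon, M. du Sautoy, A. Mann, D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem[FL]{FL} T. Finis, E. Lapid, \emph{An approximation principle for congruence subgroups}, J. Eur. Math. Soc. 20 (2018).

\bibitem[GG]{GG} M. Gerbelli-Gauthier, \emph{Limit multiplicity for unitary groups and the stable trace formula}, arXiv:2105.09834.

\bibitem[Ig]{Ig} J. Igusa, \emph{Some results on $p$-adic complex powers}, Amer. J. Math. 106 (1984).

\bibitem[KM]{KM} S. Kudla, J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).

\bibitem[LS]{LS} R. Langlands, D. Shelstad, \emph{Descent for transfer factors}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[LP]{LP} M. Larsen, R. Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011).

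\bibitem[Li]{Li} J.-S. Li, \emph{Automorphic forms with degenerate Fourier coefficients}, J. Reine Angew. Math. (1997).

\bibitem[Ma]{Ma} S. Marshall, \emph{Endoscopy and cohomology of a quasi-split $U(4)$}, arXiv:1409.0239.

\bibitem[MS]{MS} S. Marshall, S. W. Shin, \emph{Endoscopy and cohomology of $U(n,1)$}, arXiv:1804.05047.

\bibitem[Mo]{Mo} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem[No]{No} M. Nori, \emph{On subgroups of $GL_n(\F_p)$}, Invent. Math. 88 (1987).

\bibitem[Ob]{Ob} D. Oberlin, \emph{Affine dimension: measuring the vestiges of curvature}, Michigan Math. J. 51 (2003).

\bibitem[PR]{PR} G. Prasad, A. Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES 84 (1996).

\bibitem[Ra]{Ra} M. S. Raghunathan, \emph{On the congruence subgroup problem}, Publ. Math. IH\'ES 46 (1976).

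\bibitem[RS]{RS} S. Rallis, G. Schiffmann, \emph{Distributions invariantes par le groupe orthogonal}, in Lecture Notes in Math. 497, Springer, 1975.

\bibitem[Ro]{Ro} J. Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Studies 123, 1990.

\bibitem[Ros]{Ros} T. Rossmann, \emph{The average size of the kernel of a matrix and orbits of linear groups}, Proc. London Math. Soc. 117 (2018).

\bibitem[SX]{SX} P. Sarnak, X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).

\bibitem[St]{St} R. Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. 44 (1977).

\bibitem[VZ]{VZ} D. Vogan, G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).

\bibitem[We]{We} J. Weinstein, \emph{Hilbert modular forms with prescribed ramification}, Int. Math. Res. Not. (2009).

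\end{thebibliography}

\end{document}
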